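\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\one}{\mathbf 1}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}

\title[Generic growth of Sobolev norms on $\R^N$]{Generic growth of Sobolev norms\\ for mixed power Schr\"odinger equations on $\R^N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

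\begin{abstract}
We consider the nonlinear Schr\"odinger equation
\[
i\partial_tu+\Delta u+\mu|u|^{q-2}u+\nu|u|^{p-2}u=0,\qquad (t,x)\in\R\times\R^N,
\]
where $N\ge1$, $\mu\neq0$, $\nu\in\R$, $2<q<2+4/(N+1)$ and $q<p\le 2^*$. We prove that, for every $s>1$, the data whose orbit is bounded in $H^s(\R^N)$ form a meagre set, also when the mass is prescribed. In the Sobolev critical case, the normalized ground states of small mass are known to be orbitally stable in $H^1$. We show that, for $1<s\le2$, a generic nearby solution stays in $H^s$ at all times and yet is unbounded in $H^s$. For the pure power equation, focusing or defocusing, the same is true of generic $H^s$ data. When $N=1$ this covers every power below the cubic one, for which the conclusion is false.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the long time behaviour, in norms stronger than the energy norm, of the solutions to
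\begin{equation}\label{NLS}
i\partial_tu+\Delta u+f(u)=0,\qquad f(u)=\mu|u|^{q-2}u+\nu|u|^{p-2}u,\qquad (t,x)\in\R\times\R^N.
\end{equation}
Throughout, $N\ge1$, $\mu\ne0$, $\nu\in\R$ and $2<q<p<\infty$, with $p\le2^*=2N/(N-2)$ if $N\ge3$. Our motivation is the Sobolev critical case
\begin{equation}\label{crit}
N\ge3,\qquad \mu>0,\qquad \nu=1,\qquad 2<q<2+\frac4N,\qquad p=2^*.
\end{equation}

The Cauchy problem for combined powers was studied in \cite{TVZ}. Under \eqref{crit}, much is known about the standing waves lying on the mass constraint
\[
S(c)=\{u\in H^1(\R^N):\|u\|_2^2=c\}.
\]
For small $c$, Soave \cite{Soave} found a ground state, which is a local minimizer of the energy on $S(c)$. Jeanjean and Le \cite{JL} for $N\ge4$, and Wei and Wu \cite{WW} for $N=3$, found a second solution at a mountain pass level, and it is unstable by blow-up. The set $\cM_c$ of ground states is stable, by the following result of Jeanjean, Jendrej, Le and Visciglia \cite{JJLV}.

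\begin{theorem}[\cite{JJLV}]\label{thm-known}
Assume \eqref{crit}. There is a $c_0=c_0(\mu)>0$ such that, for $c\in(0,c_0)$, the set $\cM_c$ is non-empty and compact in $H^1$ up to translations. Given $u_c\in\cM_c$ and $\eps>0$, there is a $\delta>0$ such that each $u_0$ with $\|u_0-u_c\|_{H^1}<\delta$ generates a solution $u\in C(\R,H^1)$ with $\operatorname{dist}_{H^1}(u(t),\cM_c)<\eps$ for all $t\in\R$.
\end{theorem}

The next question is what these trapped solutions do as $t\to\infty$. One usually expects them to split into a ground state and radiation. We refer to \cite{CM} for this theory, and to \cite{CGP,Kim} for recent progress on its spectral hypotheses. The theory needs the small part of the solution to evolve almost linearly, and a mass subcritical term puts this in doubt. A basic test is whether the higher Sobolev norms remain bounded, or whether some energy can reach arbitrarily high frequencies.

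The growth of Sobolev norms is a classical problem, promoted by Bourgain \cite{Bou96,Bou00}. Upper bounds go back to \cite{Bou96,Bou97,Sta}, and examples of growth are rare. For the cubic equation on $\T^2$, Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} obtained growth by an arbitrarily large finite factor, see also \cite{GK}. Hani, Pausader, Tzvetkov and Visciglia \cite{HPTV} constructed unbounded orbits on $\R\times\T^d$, $d\geq2$. These works use the compact directions, which keep the waves in contact. On the whole space, unbounded orbits are known for some integrable nonlocal equations, see for example \cite{GL}, and for the logarithmic equation \cite{CG}. To our knowledge, no global solution that is bounded in $H^1$, locally bounded in $H^s$ and unbounded in $H^s$ was known for a Schr\"odinger equation with power nonlinearities on $\R^N$.

We show that this behaviour occurs, and is even the typical one, as soon as
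\begin{equation}\label{range}
2<q<2+\frac4{N+1}.
\end{equation}

\begin{definition}
A solution on an interval $I$ is a function $u\in L^\infty_{loc}(I,H^1)\cap W^{1,\infty}_{loc}(I,H^{-1})$ that satisfies \eqref{NLS} in $H^{-1}$ for a.e.\ $t$. We always take its representative in $C(I,L^2)$. For $s>1$, we denote by $\cB^s$ the set of the $u_0\in H^s$ for which there is a solution on $[0,\infty)$ with $u(0)=u_0$ and $\sup_{t\ge0}\|u(t)\|_{H^s}<\infty$.
\end{definition}

A property is called generic if it holds outside a meagre set. Here is our main result.

\begin{theorem}\label{thm-main}
Assume \eqref{range} and let $s>1$. Then $\cB^s$ is meagre in $H^s(\R^N)$. For every $c>0$, the set $\cB^s\cap S(c)$ is meagre in $H^s(\R^N)\cap S(c)$.
\end{theorem}

A datum could lie outside $\cB^s$ because its solution blows up, or because it leaves $H^s$ in finite time. In the next two theorems neither happens, and the growth takes place in infinite time.

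\begin{theorem}\label{thm-ground}
Assume \eqref{crit} and \eqref{range}. Let $c\in(0,c_0)$, $u_c\in\cM_c$, $1<s\le2$ and $\eps>0$. There is a $\delta>0$ such that, setting $\cO=\{u_0\in H^s:\|u_0-u_c\|_{H^1}<\delta\}$, the following holds.
\begin{enumerate}[label=(\roman*)]
\item Each $u_0\in\cO$ generates a solution $u\in L^\infty_{loc}(\R,H^s)$, and $\operatorname{dist}_{H^1}(u(t),\cM_c)<\eps$ for all $t\in\R$.
\item For generic $u_0\in\cO$, and for generic $u_0\in\cO\cap S(c)$,
\begin{equation}\label{growth}
\limsup_{t\to+\infty}\|u(t)\|_{H^s}=\limsup_{t\to-\infty}\|u(t)\|_{H^s}=\infty.
\end{equation}
\end{enumerate}
In particular $\cM_c$, which is a bounded subset of $H^2$, is not orbitally stable in $H^s$.
\end{theorem}

\begin{theorem}\label{thm-pure}
Assume \eqref{range} and $\nu=0$, with $\mu$ of either sign. Let $1<s\le2$. Each $u_0\in H^s(\R^N)$ generates a solution $u\in L^\infty(\R,H^1)\cap L^\infty_{loc}(\R,H^s)$, and \eqref{growth} holds for generic $u_0$.
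\end{theorem}

\begin{remark}
Generic sets are dense. Hence \eqref{growth} holds for data arbitrarily close in $H^s$ to $u_c$ in Theorem \ref{thm-ground}, and to $0$ in Theorem \ref{thm-pure}. Such solutions cannot be written as a sum of finitely many solitary waves of bounded frequencies and velocities, a free wave in $H^s$, and a remainder bounded in $H^s$.
\end{remark}

\begin{remark}
For $N=1$, condition \eqref{range} reads $2<q<4$. The endpoint cannot be included, since for $q=4$, $\nu=0$ the equation is integrable and all Sobolev norms stay bounded, see \cite{KoT}.
\end{remark}

\begin{remark}
We do not treat the range $2+4/(N+1)\le q<2+4/N$, and we obtain no growth rate. Our data are only known to lie in the space whose norm grows. In particular, we do not claim \eqref{growth} for Schwartz data.
\end{remark}

We now describe the proof of Theorem \ref{thm-main}. Baire arguments have been used for this kind of problem by Hani \cite{Hani} and by G\'erard and Grellier \cite{GG}. On $\R^N$ they are especially effective, because a perturbation can be placed far from a given datum and repeated many times. This gives

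\begin{proposition}\label{prop-baire}
Let $s>1$, and let $X$ be $H^s$ or $H^s\cap S(c)$. If $\cB^s\cap X$ is not meagre in $X$, there exist $\delta_*,C_*>0$ such that each $\varphi\in H^s$ with $\|\varphi\|_{H^s}\le\delta_*$ generates a solution on $[0,\infty)$ satisfying $\sup_{t\ge0}\|u(t)\|_{H^s}\le C_*\|\varphi\|_{H^s}$.
\end{proposition}

It then suffices to disprove this linear bound.

\begin{proposition}\label{prop-ratio}
Assume \eqref{range} and let $s>1$. For any $\Gamma,\delta>0$, there exist $\varphi\in C_c^\infty(\R^N)$ with $0<\|\varphi\|_{H^s}\le\delta$, and $T>0$, with the following property. Any solution on $[0,T]$ with $u(0)=\varphi$ and $\sup_{[0,T]}\|u(t)\|_{H^s}\le1$ satisfies $\|u(T)\|_{H^s}\ge\Gamma\|\varphi\|_{H^s}$.
\end{proposition}

The datum $\varphi$ consists of a slowly varying background and $d$ weaker waves travelling along the $x_1$ axis. Their frequencies are proportional to numbers $\kappa_1,\dots,\kappa_d$ of size $d^{-1/2}$ with $\sum\kappa_j=\sum\kappa_j^2=1$. These waves can therefore merge resonantly into one wave of frequency $1$. This conserves the kinetic energy and multiplies the squared $\dot H^s$ norm by about $d^{s-1}$. The resonance is active for every $d$, because $|u|^{q-2}u$ is not a polynomial.

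The coupling is, however, much weaker than the nonlinear frequency shifts, which stop the transfer almost at once. To overcome this we give the waves a chirp, which sweeps the detuning slowly and keeps the system locked in resonance. This mechanism is known in physics as autoresonance \cite{FF}.

To state the corresponding result, set $F(z)=|z|^{q-2}z$ and $\cR=\{0,e_1,\dots,e_d,\one\}\subset\Z^d$, where $(e_j)$ is the canonical basis and $\one=(1,\dots,1)$. For $b=(b_n)_{n\in\cR}\in\C^{d+2}$, let
\[
Z_b(\theta)=\sum_{n\in\cR}b_ne^{in\cdot\theta},\qquad F_n(b)=\big\langle F(Z_b)e^{-in\cdot\theta}\big\rangle,
\]
where $\langle\cdot\rangle$ is the mean over $\theta\in\T^d$. For $g,\omega\in\R$, the resonant system is
\begin{equation}\label{res}
i\dot b_n+gF_n(b)=0\quad(n\in\cR\setminus\{\one\}),\qquad i\dot b_\one+gF_\one(b)+\omega t\,b_\one=0.
\end{equation}

\begin{proposition}\label{prop-res}
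Let $2<q<4$, $\mu\ne0$, $d\ge6$ and $0<\iota<1/4$. There exist $0<\eta\le1/(4d+4)$, $\omega\in\R$, $t_1<t_2$, and a solution $b^*$ on $[t_1,t_2]$ of \eqref{res} with $g=\mu$, such that
\begin{equation}\label{inv}
\sum_{n\in\cR}|b^*_n|^2=1,\qquad |b^*_{e_j}|^2+|b^*_\one|^2=\eta^2\quad(1\le j\le d),
\end{equation}
and
\[
|b^*_\one(t_1)|^2\le2\iota\eta^2,\qquad |b^*_\one(t_2)|^2\ge\eta^2/4.
\]
\end{proposition}

We pass from \eqref{res} to \eqref{NLS} by a multiphase geometric optics expansion, in the tradition of \cite{JMR,CDS}.

\begin{remark}
Here is the origin of \eqref{range}. If the amplitude is $\eps^{2/(q-2)}$, the interaction takes a time of order $\eps^{-2}$. Waves of speed of order one stay in contact that long if they fill a box of length $\eps^{-2}$ in the direction $x_1$, and of width $\eps^{-1}$ in the other directions. The mass of this box is $\eps^{4/(q-2)-N-1}$, which is small exactly under \eqref{range}.
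\end{remark}

Section \ref{S2} collects the stability estimates that we need. Propositions \ref{prop-baire}, \ref{prop-res} and \ref{prop-ratio} are proved in Sections \ref{S3}, \ref{S4} and \ref{S5}. In Section \ref{S6} we establish the persistence of regularity and deduce the theorems. The frequencies $\kappa_j$ are chosen in the Appendix.

\medskip
\noindent{\bf Notation:} We write $\|\cdot\|_m$ for the norm of $L^m(\R^N)$, $x=(x_1,x')\in\R\times\R^{N-1}$, $\langle x\rangle=(1+|x|^2)^{1/2}$ and $\T=\R/2\pi\Z$. We set $\alpha=q-2$. We also set $r=N/2$ if $N\ge3$, and $r=2$ if $N\le2$. The indicator function of a set $E$ is $1_E$.

\section{Preliminary results}\label{S2}

\begin{lemma}\label{lem-str}
There exist $\epsilon_N,C>0$, depending only on $N$, with the following property. Let $\Lambda>0$ and let $w\in L^\infty(0,T;H^1)\cap W^{1,\infty}(0,T;H^{-1})$ solve $i\partial_tw+\Delta w=G+\mathcal E$, where
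\[
|G|\le(\Lambda+V)|w|,\qquad \|V\|_{L^\infty_tL^r_x}\le\epsilon_N\min\{1,\Lambda\}.
\]
Then
\[
\|w\|_{L^\infty_tL^2_x}\le Ce^{C\Lambda T}\big(\|w(0)\|_2+\|\mathcal E\|_{L^1_tL^2_x}\big).
\]
\end{lemma}

\begin{proof}
Consider the admissible pair $(m_1,m_2)=(2,2^*)$ if $N\ge3$, and $(m_1,m_2)=(8/N,4)$ if $N\le2$. In both cases $1/r=1-2/m_2$. On a subinterval $I$, set $\|w\|_I=\|w\|_{L^\infty(I,L^2)}+\|w\|_{L^{m_1}(I,L^{m_2})}$, which is finite. The Strichartz estimates \cite{KT} and H\"older's inequality give
\[
\|w\|_I\le C_1\Big(\|w(\inf I)\|_2+\|\mathcal E\|_{L^1(I,L^2)}+\big(\Lambda|I|+|I|^{1-2/m_1}\|V\|_{L^\infty_tL^r_x}\big)\|w\|_I\Big),
\]
with $C_1\geq1$. If $|I|\le1/(4C_1\Lambda)$, then $|I|^{1-2/m_1}\min\{1,\Lambda\}\le1$. For $\epsilon_N\le1/(4C_1)$ the last term can thus be absorbed, and we iterate.
\end{proof}

Decreasing $\epsilon_N$ if necessary, we may also assume, by the Sobolev embedding, that
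\begin{equation}\label{form}
\int V|z|^2\le\tfrac12\|z\|_{H^1}^2\qquad\text{whenever }\|V\|_r\le\epsilon_N.
\end{equation}
Next, fix $C_f>0$ such that, for $z_1,z_2\in\C$,
\begin{equation}\label{lip}
|f(z_1)-f(z_2)|\le C_f\big(|z_1|^{q-2}+|z_2|^{q-2}+|z_1|^{p-2}+|z_2|^{p-2}\big)|z_1-z_2|.
\end{equation}
We call a set $\cK\subset H^1$ \emph{tame} if it is bounded and if, for some $L\ge1$,
\[
\sup_{v\in\cK}\big\||v|^{p-2}1_{\{|v|>L\}}\big\|_r\le\frac{\epsilon_N}{4C_f}.
\]
By \eqref{lip}, there is then a $\Lambda\ge1$ such that any two translates $v_1,v_2$ of elements of $\cK$ satisfy
\begin{equation}\label{tame}
|f(v_1)-f(v_2)|\le(\Lambda+V)|v_1-v_2|\qquad\text{for some $V$ with }\|V\|_r\le\epsilon_N.
\end{equation}
By Lemma \ref{lem-str}, two solutions with values in $\cK$ therefore satisfy
\begin{equation}\label{L2lip}
\|u_1(t)-u_2(t)\|_2\le Ce^{C|t|}\|u_1(0)-u_2(0)\|_2,\qquad C=C(\cK).
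\end{equation}

\begin{lemma}\label{lem-tame}
The following sets are tame.
\begin{enumerate}[label=(\roman*)]
\item Bounded subsets of $H^s$, for $s>1$.
\item Bounded subsets of $H^1$, if $N\le2$ or $p<2^*$.
\item Sufficiently small $H^1$-neighbourhoods of a set that is compact in $H^1$ up to translations.
\end{enumerate}
\end{lemma}

\begin{proof}
In cases (i) and (ii) the set is bounded in $L^m$ for some $m>(p-2)r$, and
\[
\int_{\{|v|>L\}}|v|^{(p-2)r}\le L^{(p-2)r-m}\|v\|_m^m.
\]
In case (iii) we may assume $p=2^*$, so that $(p-2)r=2^*$. We have $\|v1_{\{|v|>L\}}\|_{2^*}\le2\|(|v|-L/2)_+\|_{2^*}$. The right-hand side is $2$-Lipschitz in $v\in L^{2^*}$ and invariant under translations. It tends to $0$ as $L\to\infty$, uniformly on compact sets.
\end{proof}

In particular, a solution that is bounded in $H^s$, $s>1$, is determined by its datum.

\begin{lemma}\label{lem-weak}
Let $s>1$, and let $(u_j)$ be solutions on $[0,\infty)$ with $\sup_{t\geq0}\|u_j(t)\|_{H^s}\le R$. If $u_j(0)\rightharpoonup\varphi$ in $H^s$, there is a solution $u$ on $[0,\infty)$ with $u(0)=\varphi$ and $\sup_{t\geq0}\|u(t)\|_{H^s}\le R$, and $u_j(t)\rightharpoonup u(t)$ in $H^s$ for each $t\geq 0$.
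\end{lemma}

\begin{proof}
By the equation, $(\partial_tu_j)$ is bounded in $L^\infty_tH^{-1}$. By Ascoli's theorem, a subsequence converges to some $u$, weakly in $H^s$ for each $t$, and in $C([0,T],L^2_{loc})$ for each $T$. Since $|f(z)|\le C(|z|+|z|^{p-1})$, with $p-1<2^*$ when $N\ge3$, interpolation gives $f(u_j)\to f(u)$ in $L^1_{loc}$. Hence $u$ is a solution with the stated bound. By uniqueness, the whole sequence converges.
\end{proof}

\section{The proof of Proposition \ref{prop-baire}}\label{S3}

For $R\in\mathbb N$, let $\cB^s_R$ be the set of the data in $\cB^s$ whose orbit is bounded by $R$ in $H^s$. It is closed, by Lemma \ref{lem-weak}. Since $\cB^s\cap X$ is not meagre, some $\cB_R^s$ contains a neighbourhood $\mathcal U$ in $X$ of a point $\psi\in X$.

Let $\delta_*>0$ be small, depending only on $\mathcal U$ and $\psi$. Given $\varphi$ with $0<\|\varphi\|_{H^s}\le\delta_*$, set
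\[
K=\Big\lfloor\frac{\delta_*^2}{\|\varphi\|_{H^s}^2}\Big\rfloor\ge\frac{\delta_*^2}{2\|\varphi\|_{H^s}^2},\qquad \varphi_L=\sum_{j=1}^K\varphi(\cdot-y_j),\qquad y_j=(jL,0,\dots,0).
\]
As $L\to\infty$, we have $\varphi_L\rightharpoonup0$ and $\|\varphi_L\|_{H^s}^2\to K\|\varphi\|^2_{H^s}\le\delta_*^2$.

If $X=H^s$, let $\tau_L=1$. Otherwise, choose $\tau_L>0$ such that $\tau_L\psi+\varphi_L\in S(c)$. This is possible for $L$ large, and $\tau_L^2\to1-K\|\varphi\|_2^2/c\in[1-\delta_*^2/c,1]$. In both cases $\tau_L\psi+\varphi_L\in\mathcal U$ for $L$ large, provided that $\delta_*$ is small enough. Let $u_L$ be the solution with this datum. It is bounded by $R$ in $H^s$.

For each $j$, we have $u_L(0,\cdot+y_j)\rightharpoonup\varphi$ as $L\to\infty$. By Lemma \ref{lem-weak} and uniqueness, $\varphi$ generates a solution $u$ on $[0,\infty)$, and $u_L(t,\cdot+y_j)\rightharpoonup u(t)$ for all $j$ and $t$. Take the $H^s$ scalar product of $u_L(t)$ with $\sum_ju(t,\cdot-y_j)$ and let $L\to\infty$. We obtain
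\[
K\|u(t)\|_{H^s}^2\le R\sqrt K\,\|u(t)\|_{H^s}.
\]
Hence $\|u(t)\|_{H^s}\le R/\sqrt K\le\sqrt2\,R\,\delta_*^{-1}\|\varphi\|_{H^s}$ for all $t\ge0$. \qed

\section{The proof of Proposition \ref{prop-res}}\label{S4}

Let $\gamma=q/2\in(1,2)$ and $H(b)=\gamma^{-1}\langle|Z_b|^{2\gamma}\rangle$, so that $F_n=\partial H/\partial\bar b_n$. The function $H$ is invariant under multiplication of $b$ by a phase, and under the translations of $\theta$. It follows that, for all $g$ and $\omega$, the left-hand sides in \eqref{inv} are conserved by \eqref{res}. Moreover, if $b$ satisfies \eqref{inv} with $\eta\le1/(4d+4)$, then
\begin{equation}\label{Zb}
\tfrac12\le|Z_b|\le\tfrac54\quad\text{on }\T^d.
\end{equation}
Thus $H$ is smooth near such points. We proceed in three steps.

\medskip
\noindent\textbf{Step 1:} \emph{Reduction to one degree of freedom.}

\smallskip
Write $b_n=\sqrt{I_n}e^{i\phi_n}$. For $g=\mu$, system \eqref{res} becomes
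\[
\dot I_n=-\mu\,\partial_{\phi_n}H,\qquad \dot\phi_n=\mu\,\partial_{I_n}H+\omega t\,1_{\{n=\one\}}.
\]
By the invariances above, $H$ depends on the angles only through
\[
\Theta=\phi_\one+(d-1)\phi_0-\sum_{j=1}^d\phi_{e_j}.
\]
Under \eqref{inv}, the actions are $I_\one=I$, $I_{e_j}=\eta^2-I$ and $I_0=1-d\eta^2+(d-1)I$. Let $h(I,\Theta)$ be the corresponding value of $H$. Then
\begin{equation}\label{red}
\dot I=-\mu h_\Theta,\qquad \dot\Theta=\mu h_I+\omega t.
\end{equation}
Conversely, a solution of \eqref{red} with $0<I<\eta^2$ gives a solution of \eqref{res} and \eqref{inv}, by integrating the equations for the angles $\phi_n$.

Complex conjugation shows that $h$ is even in $\Theta$. It is also $2\pi$-periodic, and so
\begin{equation}\label{even}
h_\Theta=h_{I\Theta}=0\qquad\text{for }\Theta\in\{0,\pi\}.
\end{equation}

\medskip
\noindent\textbf{Step 2:} \emph{For $\eta$ small, there is a $\Theta_0\in\{0,\pi\}$ such that}
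\begin{equation}\label{concave}
h_{II}(I,\Theta_0)<0\quad\text{and}\quad h_{\Theta\Theta}(I,\Theta_0)<0\qquad\text{for all }I\in[\iota\eta^2,\eta^2/2].
\end{equation}

Write $I=\eta^2\zeta$, with $\zeta$ in a fixed compact subinterval of $(0,1)$. We have $\gamma h=\langle|B+w|^{2\gamma}\rangle$, where
\[
w=\eta\sqrt{1-\zeta}\sum_{j=1}^de^{i\theta_j}+\eta\sqrt\zeta\,e^{i(\Theta+\one\cdot\theta)},\qquad B^2=1-\mathfrak m,\qquad \mathfrak m=\langle|w|^2\rangle=\eta^2\big(d-(d-1)\zeta\big).
\]
For $\eta$ small,
\[
\gamma h=\sum_{l,m\ge0}\binom\gamma l\binom\gamma mB^{2\gamma-l-m}\langle w^l\bar w^m\rangle .
\]
This is a convergent power series in $\eta$, and the expansions below can be differentiated in $(\zeta,\Theta)$.

Consider a monomial in the expansion of $w^l\bar w^m$. Let $a_j$ be the net power of the factor $e^{i\theta_j}$, and let $a_*$ be that of the factor $e^{i(\Theta+\one\cdot\theta)}$. The mean of the monomial is non-zero only if $a_j=-a_*$ for all $j$.

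If $a_*=0$, then $l=m$ and the monomial does not depend on $\Theta$. If $a_*\ne0$, its degree is at least $d+1$. Equality holds only for $(l,m)=(d,1)$ or $(1,d)$, and each of these two cases contributes $d!$ monomials. Hence
\[
h_{\Theta\Theta}=-2\,d!\binom\gamma d\,\eta^{d+1}\zeta^{1/2}(1-\zeta)^{d/2}\cos\Theta+O(\eta^{d+2}).
\]
Since $\gamma$ is not an integer, $\binom\gamma d\neq0$. We choose $\Theta_0$ such that $\binom\gamma d\cos\Theta_0>0$. This gives the second inequality in \eqref{concave}.

Next, $\langle|w|^4\rangle=2\mathfrak m^2-\mathfrak s$, with $\mathfrak s=\eta^4(d(1-\zeta)^2+\zeta^2)$. Since $d\ge6$,
\begin{align*}
\gamma h&=(1-\mathfrak m)^\gamma+\gamma^2(1-\mathfrak m)^{\gamma-1}\mathfrak m+\binom\gamma2^2(2\mathfrak m^2-\mathfrak s)+O(\eta^6)\\
&=1+\gamma(\gamma-1)\mathfrak m+\binom\gamma2(\gamma^2-3\gamma+1)\mathfrak m^2-\binom\gamma2^2\mathfrak s+O(\eta^6).
\end{align*}
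Therefore
\[
\gamma h_{II}=2\binom\gamma2(\gamma^2-3\gamma+1)(d-1)^2-2\binom\gamma2^2(d+1)+O(\eta^2).
\]
As $\gamma^2-3\gamma+1<0$ on $(1,2)$, this proves \eqref{concave}. From now on $\eta$ is fixed.

\medskip
\noindent\textbf{Step 3:} \emph{The slow sweep.}

\smallskip
Take $\omega=\mu\delta$ with $\delta>0$ small, and set $\tau=\delta t$. With $X=(I,\Theta)$, system \eqref{red} reads
\[
\dot X=\mathbf V(X,\tau),\qquad \mathbf V=\mu\,(-h_\Theta,\ h_I+\tau).
\]
By \eqref{concave}, the relation $h_I(I^0(\tau),\Theta_0)=-\tau$ defines a smooth increasing bijection $I^0$ from an interval $[\tau_1,\tau_2]$ onto $[\iota\eta^2,\eta^2/2]$. By \eqref{even}, the point $X^0(\tau)=(I^0(\tau),\Theta_0)$ is a zero of $\mathbf V(\cdot,\tau)$, and the Jacobian matrix at this point is
\[
\mathbf J(\tau)=\mu\begin{pmatrix}0&|h_{\Theta\Theta}|\\-|h_{II}|&0\end{pmatrix}.
\]
This matrix is invertible. We can thus define smooth functions $X^1(\tau)$ and $X^2(\tau)$ by
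\[
\mathbf JX^1=\partial_\tau X^0,\qquad \mathbf JX^2=\partial_\tau X^1-\tfrac12D_X^2\mathbf V(X^0,\tau)[X^1,X^1].
\]
Then $X^{app}=X^0+\delta X^1+\delta^2X^2$ solves \eqref{red} up to an error $O(\delta^3)$.

Let $t_1=\tau_1/\delta$ and $t_2=\tau_2/\delta$. Let $X$ be the solution with $X(t_1)=X^{app}(\tau_1)$, and set $z=X-X^{app}$. As long as $|z|\le\delta$,
\[
\dot z=\mathbf J(\tau)z+O(\delta|z|+\delta^3).
\]
Consider $E=|h_{II}|z_1^2+|h_{\Theta\Theta}|z_2^2$, with coefficients evaluated at $X^0(\tau)$. It is comparable to $|z|^2$, and the term $\mathbf Jz$ does not contribute to its derivative. Hence
\[
\dot E\le C\big(\delta E+\delta^3\sqrt E\big)\le C(2\delta E+\delta^5).
\]
Since $t_2-t_1=O(1/\delta)$, Gronwall's lemma gives $|z|\le C\delta^2$. For $\delta$ small this improves the bound $|z|\le\delta$, which therefore holds on all of $[t_1,t_2]$. In particular $0<I<\eta^2$ on this interval, and
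\[
I(t_1)=\iota\eta^2+O(\delta),\qquad I(t_2)=\eta^2/2+O(\delta).
\]
The proposition follows by taking $\delta$ small. \qed

\section{The proof of Proposition \ref{prop-ratio}}\label{S5}

Note that \eqref{range} implies $q<4$, so that Proposition \ref{prop-res} applies. We proceed in five steps.

\medskip
\noindent\textbf{Step 1:} \emph{Choice of the parameters.}

\smallskip
Fix $a=e^{-\Phi}$, where $\Phi\in C^\infty(\R^N)$ is non-negative, vanishes on the unit ball $B_1$, and equals $|Y|$ for $|Y|$ large. Let $c_a=|B_1|^{1/2}/\|a\|_2$. Choose an even integer $d\ge6$ so large that $\iota:=(2/d)^{s-1}$ satisfies
\begin{equation}\label{iota}
\iota<1/4,\qquad 13\,\iota\,\Gamma^2<c_a^2.
\end{equation}
Let $\kappa\in\R^d$ be given by Lemma \ref{lem-freq}, and let $\eta,\omega,t_1,t_2,b^*$ be given by Proposition \ref{prop-res}. Set $\beta=|b^*_\one(t_2)|\ge\eta/2$. Since $\sum_j|\kappa_j|^{2s}\le\iota$,
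\[
\sum_{n\in\cR}|n\cdot\kappa|^{2s}|b_n^*(t_1)|^2\le3\iota\eta^2\le12\iota\beta^2.
\]
We can therefore fix $\rho\ge1$ such that, with $\xi_n=(\rho\,n\cdot\kappa,0,\dots,0)\in\R^N$,
\begin{equation}\label{rho}
\sum_{n\in\cR}\langle\xi_n\rangle^{2s}|b_n^*(t_1)|^2\le13\,\iota\,\rho^{2s}\beta^2.
\end{equation}
Finally, using \eqref{range}, fix an integer $\ell\ge2$ such that
\begin{equation}\label{ell}
\ell\Big(\frac4\alpha-N-1\Big)>N,\qquad \frac{2\ell(p-q)}\alpha>1.
\end{equation}

The only remaining parameter is $M\to\infty$, and no constant below depends on it. We set
\[
k=M^\ell,\qquad \eps=\frac\rho k,\qquad A=\eps^{2/\alpha},\qquad T=\frac{t_2-t_1}{\eps^2}.
\]
The function $A\,U(t_1+\eps^2t,\eps x)$ solves \eqref{NLS} if and only if $U(t,y)$ solves
\begin{equation}\label{scaled}
i\partial_tU+\Delta U+\mu F(U)+\tilde\nu M^{-1}|U|^{p-2}U=0,\qquad \tilde\nu=\nu MA^{p-q}.
\end{equation}
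By \eqref{ell}, $|\tilde\nu|\le1$ for $M$ large. We treat $\tilde\nu$ as a parameter in $[-1,1]$, and all bounds will be uniform with respect to it.

\medskip
\noindent\textbf{Step 2:} \emph{The phases.}

\smallskip
For $n\in\Z^d$, let
\[
P_n=(n\cdot\kappa)^2-\sum_jn_j\kappa_j^2,\qquad Q_n=(n\cdot\kappa)\sum_jn_j\kappa_j^2-\sum_jn_j\kappa_j^3,
\]
and let $P$, $Q$ be the Fourier multipliers on $\T^d$ with these symbols. We have $P_n=0$ for $n\in\cR$, while
\[
Q_0=Q_{e_j}=0,\qquad Q_\one=1-\sum_j\kappa_j^3>0.
\]
Set $\lambda=\omega/(8Q_\one)$, and introduce the slow variable and the chirped phases
\[
Y=\Big(\frac{y_1}{kM},\frac{y'}M\Big),\qquad \theta_j(t,y_1)=k\kappa_jy_1-k^2\kappa_j^2t+\lambda\kappa_j\Big(\frac{y_1}k-2\kappa_jt\Big)^2.
\]
Let $\vartheta=n\cdot\theta(t,y_1)$ and $S_n=\sum_jn_j\kappa_j(MY_1-2\kappa_jt)$. Direct computation gives
\begin{gather*}
\partial_{y_1}\vartheta=k\,n\cdot\kappa+2\lambda k^{-1}S_n,\qquad \partial_{y_1}^2\vartheta=2\lambda k^{-2}\,n\cdot\kappa,\\
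\partial_t\vartheta+(\partial_{y_1}\vartheta)^2=(k^2+4\lambda MY_1)P_n-8\lambda tQ_n+4\lambda^2k^{-2}S_n^2.
\end{gather*}

Let $\cP$ be the space of the smooth functions of $(t,Y,\theta)\in[t_1,t_2]\times\R^N\times\T^d$ whose derivatives of all orders grow at most polynomially in $Y$. We look for $U$ in the form $a(Y)W(t,Y,\theta(t,y_1))$, with $W\in\cP$. By the formulas above, the left-hand side of \eqref{scaled} is then $a\,\mathcal N(W)$, evaluated at $\theta=\theta(t,y_1)$, where
\begin{multline}\label{profile}
\mathcal N(W)=-(M^{2\ell}+4\lambda MY_1)PW+(i\partial_t+8\lambda tQ)W+\mu a^\alpha F(W)\\
+\tilde\nu M^{-1}a^{p-2}|W|^{p-2}W+\sum_{m=1}^{2\ell+2}M^{-m}D_mW.
\end{multline}
Here the $D_m$ are differential operators in $(Y,\theta)$, with coefficients in $\cP$ that do not depend on $M$. They collect the following terms:
\begin{itemize}
\item those with $k^{-2}S_n^2$, of order at most $M^{2-2\ell}\le M^{-2}$;
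\item those with $\partial_{y_1}^2\vartheta$, of order $M^{-2\ell}$;
\item those in which a derivative falls on $Y$, of order at most $M^{-1}$.
\end{itemize}
We have used that each $a^{-1}\partial_Y^ja$ is bounded.

\medskip
\noindent\textbf{Step 3:} \emph{An approximate solution of arbitrary order.}

\smallskip
Let $\Pi$ be the projection onto the Fourier modes $n\in\cR$, and let $\Pi^\perp=1-\Pi$. We have $\Pi P=0$. By the Diophantine bound in Lemma \ref{lem-freq}, $P$ is a bijection of $\Pi^\perp\cP$.

We insert $W=\sum_{m\ge0}M^{-m}W_m$ in \eqref{profile} and expand in powers of $M$. The positive powers disappear if $\Pi^\perp W_m=0$ for $m<2\ell$, which we impose. The coefficient of $M^{-m}$, $m\ge0$, vanishes if
\begin{equation}\label{Em}
PW_{m+2\ell}+4\lambda Y_1PW_{m+1}=(i\partial_t+8\lambda tQ)W_m+
\begin{cases}\mu a^\alpha F(W_0),&m=0,\\ \mu a^\alpha F'(W_0)W_m+G_m,&m\ge1.\end{cases}
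\end{equation}
Here $F'$ is the real differential of $F$, and $G_m$ depends only on $W_0,\dots,W_{m-1}$.

For $m=0$, write $W_0=Z_{b(t,Y)}$. Since $8\lambda Q_\one=\omega$, the image of \eqref{Em} under $\Pi$ is exactly \eqref{res} with $g=\mu a(Y)^\alpha$. We solve it with the datum $b(t_1,Y)=b^*(t_1)$. By the conservation of \eqref{inv} and by \eqref{Zb}, the solution exists on $[t_1,t_2]$ and $1/2\le|W_0|\le5/4$. It depends smoothly on $g$, and all derivatives of $a^\alpha$ are bounded. Hence all derivatives of $W_0$ are bounded. Moreover,
\begin{equation}\label{plateau}
b(t,Y)=b^*(t)\qquad\text{for }Y\in B_1.
\end{equation}
The image of \eqref{Em} under $\Pi^\perp$ then determines $\Pi^\perp W_{2\ell}\in\cP$.

Now let $m\ge1$. Suppose that $W_0,\dots,W_{m-1}$, and the functions $\Pi^\perp W_j$ for $j<m+2\ell$, are known and belong to $\cP$. Since the nonlinearity is smooth near the range of $W_0$, we have $G_m\in\cP$. The image of \eqref{Em} under $\Pi$ is a linear system of ordinary differential equations in $t$ for $\Pi W_m$. Its coefficients are bounded with all their derivatives, and its source belongs to $\cP$. We solve it with zero datum at $t_1$, and Gronwall's lemma gives $\Pi W_m\in\cP$. The image of \eqref{Em} under $\Pi^\perp$ then determines $\Pi^\perp W_{m+2\ell}\in\cP$. This completes the induction.

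Given an integer $J\geq 2\ell$, let $W^J=\sum_{m=0}^JM^{-m}W_m$. On the set $\{|Y|\le2\log^2M\}$ we have $W^J-W_0=O(M^{-1/2})$. There, Taylor's formula and \eqref{Em} for $m\le J-2\ell$ give
\[
|\mathcal N(W^J)|\le C_J\langle Y\rangle^{C_J}M^{2\ell-J-1}.
\]
Let $\chi\in C_c^\infty(B_2)$ satisfy $0\le\chi\le1$ and $\chi=1$ on $B_1$. For $0\le t\le T$, define
\[
v(t,x)=A\,\chi\Big(\frac Y{\log^2M}\Big)\,a(Y)\,W^J\big(t',Y,\theta(t',y_1)\big),\qquad t'=t_1+\eps^2t,\quad y=\eps x.
\]
This function is smooth and compactly supported in $x$, and $|v|\le2A$ for $M$ large. Its natural size is
\[
\sigma:=\|A\,a(Y)\|_{L^2_x}=\|a\|_2\big(\rho M^N\eps^{4/\alpha-N-1}\big)^{1/2}.
\]
By \eqref{ell}, $\sigma$ is a constant multiple of a negative power of $M$.

Where $\chi\ne1$ we have $a\le e^{-\log^2M}$. Hence all errors due to the cut-off are smaller than any power of $M$, and
\begin{equation}\label{error}
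\mathcal E:=i\partial_tv+\Delta v+f(v)\qquad\text{satisfies}\qquad \sup_{[0,T]}\|\mathcal E(t)\|_2\le C_JM^{2\ell-J-1}.
\end{equation}

\medskip
\noindent\textbf{Step 4:} \emph{The Sobolev norms of $v$.}

\smallskip
In the variable $x$, we have
\[
|\nabla_xY|\le\eps/M,\qquad \partial_{x_1}\theta_j=\rho\kappa_j+O(\eps^2M\langle Y\rangle),\qquad \partial_{x_1}^2\theta_j=O(\eps^4),
\]
and the higher derivatives of $Y$ and $\theta_j$ vanish. Since $\eps^2M\to0$ and $a$ decays exponentially, it follows that, uniformly in $t\in[0,T]$ and for every integer $m\geq0$,
\[
\Big\|v-\sum_{n\in\cR}e^{i\xi_n\cdot x}h_n\Big\|_{H^m}=O(\sigma/M),\qquad \|h_n\|_2\le\sigma,\qquad \|\nabla h_n\|_{H^m}=o(\sigma),
\]
where $h_n=A\,a(Y)\,b_n(t',Y)\,e^{i(n\cdot\theta-\xi_n\cdot x)}$.

Let $\psi$ be a smooth function whose gradient has polynomial growth. The bound on $\nabla h_n$ shows that
\[
\psi(D)(e^{i\xi_n\cdot x}h_n)=\psi(\xi_n)e^{i\xi_n\cdot x}h_n+o(\sigma)\quad\text{in }L^2.
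\]
The $\xi_n$, $n\in\cR$, are distinct. One integration by parts therefore shows that the scalar products of the different functions $e^{i\xi_n\cdot x}h_n$ are $o(\sigma^2)$. Thus
\begin{equation}\label{mult}
\|\psi(D)v(t)\|_2^2=\sum_{n\in\cR}|\psi(\xi_n)|^2\|h_n(t)\|_2^2+o(\sigma^2).
\end{equation}
In particular $\sup_{[0,T]}\|v(t)\|_{H^s}=O(\sigma)$.

We set $\varphi=v(0)\in C_c^\infty(\R^N)$. Since $\|h_n(0)\|_2=|b_n^*(t_1)|\sigma$, relations \eqref{mult} and \eqref{rho} give
\begin{equation}\label{initial}
0<\|\varphi\|_{H^s}\le\big(\sqrt{13\iota}+o(1)\big)\rho^s\beta\sigma.
\end{equation}
Next, fix $\psi_0\in C_c^\infty(\R^N)$ with $0\le\psi_0(\xi)\le\langle\xi\rangle^s$ and $\psi_0(\xi_\one)=\rho^s$. By \eqref{plateau}, $\|h_\one(T)\|_2\ge c_a\beta\sigma$. Hence
\begin{equation}\label{final}
\|\psi_0(D)v(T)\|_2\ge\big(c_a-o(1)\big)\rho^s\beta\sigma.
\end{equation}

\medskip
\noindent\textbf{Step 5:} \emph{Comparison with the exact solution.}

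\smallskip
Let $u$ be a solution on $[0,T]$ with $u(0)=\varphi$ and $\sup_{[0,T]}\|u(t)\|_{H^s}\le1$. Then $w=u-v$ satisfies $w(0)=0$, $\|w\|_{H^s}\le2$ and
\[
i\partial_tw+\Delta w=-\big(f(u)-f(v)\big)-\mathcal E.
\]
Let $\bar p=4/(N-2)$ if $N\ge3$, and $\bar p=\max\{p-2,1\}$ if $N\le2$. Then $\bar p\ge p-2>\alpha$ and $\||w|^{\bar p}\|_r\le C\|w\|_{H^1}^{\bar p}$. We use \eqref{lip} and $|v|\le2A$, and we distinguish the regions $|w|\le A$ and $|w|>A$. Since $A^\alpha=\eps^2$, we obtain
\[
|f(u)-f(v)|\le(\Lambda+V)|w|,\qquad \Lambda=C\eps^2,\qquad V=C\eps^2\big(|w|/A\big)^{\bar p}.
\]
Thus $\|V\|_r\le\epsilon_N\min\{1,\Lambda\}$ whenever $\|w\|_{H^1}\le c_1A$, for a small constant $c_1>0$.

By interpolation, $\|w\|_{H^1}\le2\|w\|_2^{1-1/s}$. Recall that $A$ and $\sigma$ are constant multiples of powers of $M$. We can therefore fix $J_0$ such that $M^{-J_0}=o(\sigma)$, and such that, for $M$ large, $\|w\|_2\le M^{-J_0}$ implies $\|w\|_{H^1}\le c_1A$. We then fix an integer $J\ge J_0+4\ell$.

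Let $[0,T']\subset[0,T]$ be an interval on which $\|w\|_2\le M^{-J_0}$. Since $\Lambda T=C(t_2-t_1)$ does not depend on $M$, Lemma \ref{lem-str} and \eqref{error} give
\[
\sup_{[0,T']}\|w\|_2\le C\,TM^{2\ell-J-1}\le CM^{4\ell-J-1}\le CM^{-J_0-1}.
\]
For $M$ large, the continuity of $t\mapsto\|w(t)\|_2$ shows that we can take $T'=T$. In particular $\|w(T)\|_2=o(\sigma)$, and \eqref{final} yields
\[
\|u(T)\|_{H^s}\ge\|\psi_0(D)u(T)\|_2\ge\big(c_a-o(1)\big)\rho^s\beta\sigma.
\]
In view of \eqref{initial} and \eqref{iota}, we conclude that $\|u(T)\|_{H^s}\ge\Gamma\|\varphi\|_{H^s}$ for $M$ large. Since $\sigma\to0$, we also have $\|\varphi\|_{H^s}\le\delta$ for $M$ large. \qed

\section{Proofs of the main theorems}\label{S6}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Suppose that one of the two sets is not meagre, and let $\delta_*,C_*$ be given by Proposition \ref{prop-baire}. Apply Proposition \ref{prop-ratio} with $\Gamma=2C_*$ and $\delta=\min\{\delta_*,1/C_*\}$. The solution with datum $\varphi$ is bounded by $C_*\|\varphi\|_{H^s}\le1$ in $H^s$. It must then satisfy $\|u(T)\|_{H^s}\ge2C_*\|\varphi\|_{H^s}$, a contradiction.
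\end{proof}

For the other two theorems we need the persistence of regularity. We prove it by combining Kato's time differentiation argument \cite{Kato} with nonlinear interpolation in the manner of \cite{Tartar}.

\begin{lemma}\label{lem-pers}
Let $\cK$ be tame, and let $\mathcal U$ be an open subset of $H^1$. Assume that each $u_0\in\mathcal U$ generates a solution on $\R$ with values in $\cK$. If $1<s\le2$ and $u_0\in\mathcal U\cap H^s$, this solution belongs to $L^\infty_{loc}(\R,H^s)$.
\end{lemma}

\begin{proof}
Fix $T>0$. The constants below depend on $\cK$ and $T$.

First let $u_0\in\mathcal U\cap H^2$. We claim that $\|f(u_0)\|_2\le C\|u_0\|_{H^2}$. For $N\le2$ this follows from the bound in $H^1$. For $N\ge3$ it follows from the Gagliardo--Nirenberg inequality
\[
\big\||u_0|^{2^*-1}\big\|_2\le C\|\nabla u_0\|_2^{2^*-2}\|\Delta u_0\|_2.
\]
Apply Lemma \ref{lem-str} to $w=u-u_0$, using \eqref{tame}, with $\mathcal E=-\Delta u_0-f(u_0)$. This gives $\|u(h)-u_0\|_2\le Ch\|u_0\|_{H^2}$ for $0<h\le1$. By \eqref{L2lip}, applied to $u$ and $u(\cdot+h)$, we deduce that $\|\partial_tu\|_{L^\infty(-T,T;L^2)}\le C\|u_0\|_{H^2}$.

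For a.e.\ $t\in[-T,T]$ we have $-\Delta u=i\partial_tu+f(u)$. Let $\partial^h$ be a spatial difference quotient, and test this equation with $\partial^{-h}\partial^hu$. By \eqref{tame} and \eqref{form},
\begin{equation}\label{ell2}
\|\nabla\partial^hu\|_2^2\le\|\partial_tu\|_2\|\nabla\partial^hu\|_2+\Lambda\|\nabla u\|_2^2+\tfrac12\|\partial^hu\|_{H^1}^2.
\end{equation}
Letting $h\to0$ and using weak continuity in time, we obtain
\begin{equation}\label{H2}
\sup_{|t|\le T}\|u(t)\|_{H^2}\le C\big(1+\|u_0\|_{H^2}\big).
\end{equation}

Now let $1<s<2$ and $u_0\in\mathcal U\cap H^s$. Let $u_0^j$ be the Fourier truncation of $u_0$ to $\{|\xi|\le2^j\}$. For $j$ large, $u_0^j\in\mathcal U$. We apply \eqref{H2} to the solution with datum $u_0^j$, and compare this solution with $u$ by \eqref{L2lip}. For $|t|\le T$, we get
\[
\|\widehat{u(t)}\|_{L^2(2^j<|\xi|\le2^{j+1})}\le C\Big(\|u_0-u_0^j\|_2+2^{-2j}\big(1+\|u_0^j\|_{H^2}\big)\Big).
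\]
Multiply by $2^{js}$, square, and sum over $j$. Since $0<s<2$, the sum is at most $C(1+\|u_0\|_{H^s}^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-ground}]
By Lemma \ref{lem-tame}(iii), we may decrease $\eps$ so that the $\eps$-neighbourhood of $\cM_c$ in $H^1$ is tame. Take $\delta$ from Theorem \ref{thm-known}. Then (i) follows from Lemma \ref{lem-pers}.

If $u_0\in\cO\setminus\cB^s$, its solution is unbounded in $H^s$ on $[0,\infty)$, and it is locally bounded by (i). The first limit in \eqref{growth} is therefore infinite. Since $\overline{u(-t)}$ is also a solution, the second limit is infinite when $\overline{u_0}\notin\cB^s$. Complex conjugation is a homeomorphism of $H^s$ and of $H^s\cap S(c)$, so (ii) follows from Theorem \ref{thm-main}.

Finally, an element of $\cM_c$ solves $-\Delta u=\lambda u+f(u)$ for some $\lambda\in\R$. Testing with $u$ shows that $\lambda$ is bounded on $\cM_c$. Then \eqref{ell2}, with $\lambda u$ in place of $i\partial_tu$, shows that $\cM_c$ is bounded in $H^2$. In particular $u_c\in\cO$. By Baire's theorem, $u_c$ is a limit in $H^s$ of data satisfying \eqref{growth}, which proves the last assertion.
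\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-pure}]
As $\nu=0$, we may take $p>q$ Sobolev subcritical. Since $q<2+4/N$, the Cauchy problem is globally well posed in $H^1$, and the solutions issued from a bounded subset of $H^1$ remain in a bounded subset of $H^1$, see \cite[Section 6.1]{Caz}. By Lemma \ref{lem-tame}(ii), we can apply Lemma \ref{lem-pers} to any ball of $H^1$. We conclude as in the previous proof.
\end{proof}

\section{Appendix}

For $n\in\Z^d$ and $\kappa\in\R^d$, let $P_n(\kappa)=(n\cdot\kappa)^2-\sum_jn_j\kappa_j^2$.

\begin{lemma}\label{lem-freq}
Let $d\ge6$ be even. There exist $\kappa\in\R^d$ and $c_d>0$ such that
\begin{enumerate}[label=(\roman*)]
\item $\sum_j\kappa_j=\sum_j\kappa_j^2=1$ and $\max_j\kappa_j^2<2/d$;
\item $P_n(\kappa)=0$ for $n\in\cR$, and $|P_n(\kappa)|\ge c_d|n|^{-4d-4}$ for $n\in\Z^d\setminus\cR$;
\item the numbers $n\cdot\kappa$, $n\in\cR$, are distinct.
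\end{enumerate}
\end{lemma}

\begin{proof}
The set $\Sigma=\{\kappa:\sum_j\kappa_j=\sum_j\kappa_j^2=1\}$ is a sphere of dimension $d-2$. It contains the point with coordinates
\[
\kappa_j=\frac1d+(-1)^j\sqrt{\frac1d-\frac1{d^2}}.
\]
Since $1/d+d^{-1/2}<\sqrt{2/d}$ for $d\ge6$, condition (i) holds on a non-empty open subset of $\Sigma$. Clearly $P_n=0$ on $\Sigma$ for $n\in\cR$.

We claim that $\max_\Sigma|P_n|\ge8/9$ for $n\notin\cR$. If some $n_j\notin\{0,1\}$, we use the point $e_j\in\Sigma$, where $P_n=n_j^2-n_j\ge2$. Otherwise there are distinct indices $i,j,l$ with $n_i=n_j=1$ and $n_l=0$. We then use the point $\frac23e_i+\frac23e_j-\frac13e_l\in\Sigma$, where $P_n=8/9$.

Next, let $\mathsf p\not\equiv0$ be a trigonometric polynomial of degree at most $2$ in one variable $\phi$. Up to a constant, $|\mathsf p|$ is a product of at most four factors $|e^{i\phi}-z_j|$. For $0<t<1$, each factor is larger than $t^{1/4}$ times its maximum, outside an arc of length at most $Ct^{1/4}$. Hence the set $\{|\mathsf p|<t\max|\mathsf p|\}$ has measure at most $Ct^{1/4}$.

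We apply this to $P_n$ on each great circle of $\Sigma$ through a maximum point of $|P_n|$, and we integrate in geodesic polar coordinates. For $n\notin\cR$, this gives
\[
\operatorname{meas}\{\kappa\in\Sigma:|P_n(\kappa)|<c_d|n|^{-4d-4}\}\le C(d)\,c_d^{1/4}|n|^{-d-1}.
\]
The sum of these measures over $n$ tends to $0$ with $c_d$. For $c_d$ small, some $\kappa$ therefore satisfies both (i) and (ii).

Finally, $P_{2e_j}=2\kappa_j^2$ and $P_{e_i-e_j}=2\kappa_j(\kappa_j-\kappa_i)$ for $i\neq j$. By (ii), the $\kappa_j$ are non-zero and distinct. By (i), they differ from $\one\cdot\kappa=1$. This proves (iii).
\end{proof}

\end{document}
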